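\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\def\R{\mathbb{R}}
\def\Sp{\mathbb{S}}
\def\cA{\mathcal{A}}
\def\d{{\,\rm d}}
\def\eps{\varepsilon}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}

\title[Thickness and observability]{\bf Thickness and observability for fractional Schr\"odinger equations on $\R^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that, in every dimension $n\ge2$ and for every order $s>2$, the fractional Schr\"odinger equation on $\R^n$ is observable from a measurable set if and only if the set is thick. The time is arbitrary, and a real analytic potential is allowed. The statement is false for $1\le s<2$. We first obtain a non-concentration bound, with no loss in the frequency, for functions with spectrum near a sphere. We then deduce a Logvinenko--Sereda inequality for annuli of radius $\lambda$ and width $\lambda^{-1-\delta}$, uniform in $\lambda$. The same method shows that every measurable set with the geometric control condition is observable for all $s>1$, including the usual Schr\"odinger equation.
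\end{abstract}
\maketitle

\section{Introduction}

A measurable set $E\subset\R^n$ is \emph{thick} if there are $L_0,\gamma_0>0$ such that $|E\cap Q|\ge\gamma_0|Q|$ for every cube $Q$ of side $L_0$. By \cite{EV,WWZZ}, these are exactly the sets from which the heat equation is observable. Wang and Zhang proved that they also observe the fractional heat equation
$$\partial_tu+\Lambda^su=au,\qquad \Lambda^s=(-\Delta)^{s/2},\quad s>1,$$
when $a$ is analytic in $x$ \cite{WZ}, and, for $s=2$, when $a$ is real and bounded \cite{WZ2}. We consider the time-independent form of their first hypothesis.
\begin{description}
\item[(A)] $a=a(x)$ is real and $\|\partial^ja\|_\infty\le C^{|j|+1}j!$ for all $j\in\mathbb N^n$.
\end{description}
Put $H=\Lambda^s-a$. If $s>1$, {\bf(A)} holds and $E$ is thick, then \cite[Theorem 1.2(i)]{WZ} provides $C>0$ and $\vartheta\in(0,1)$ with
\begin{equation}\label{WZ}
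\|e^{-H}u_0\|_{L^2(\R^n)}\le C\|e^{-H}u_0\|_{L^2(E)}^\vartheta\|u_0\|_{L^2(\R^n)}^{1-\vartheta}.
\end{equation}

The thickness condition comes from the Logvinenko--Sereda theorem \cite{Ko}: if the spectrum (Fourier support) of $f$ lies in a ball of radius $\lambda$, then
\begin{equation}\label{LS}
\|f\|_{L^2(\R^n)}\le Ce^{C\lambda}\|f\|_{L^2(E)},\qquad C=C(n,L_0,\gamma_0).
\end{equation}
For parabolic equations, dissipation pays for the factor $e^{C\lambda}$. We ask whether thickness is still the right condition when there is no dissipation. In other words, for which $E$ do the solutions of
\begin{equation}\label{Sch}
i\partial_tu=\Lambda^su-a(x)u,\qquad u(0)=u_0\in L^2(\R^n),
\end{equation}
satisfy
\begin{equation}\label{obs}
\int_{\R^n}|u_0|^2\d x\le C\int_0^T\int_E|u(t,x)|^2\d x\d t\,?
\end{equation}

Let $a=0$. Thickness is necessary, and on the line it is sufficient for $s=2$ \cite{MP,HWW,SSY}. For $n\ge2$ the sufficient conditions known to us all ask for more: periodicity \cite{Ta,LM}, thickness at scales that shrink at infinity \cite{LY}, or a geometric control condition for a uniformly continuous weight \cite{GJM,MP,GK}. By the resolvent method \cite{BZ}, the problem is to prove \eqref{LS} with a constant independent of $\lambda$ when the spectrum lies in a thin annulus of radius $\lambda$. For annuli of fixed width, \cite{GJM} does this on neighborhoods of geometric control sets, and \cite{JS} treats radial functions. A general thick set may miss whole lines, and it may be irregular at every scale between $1/\lambda$ and $1$.

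Our first result is an upper bound. Let $\Sp$ be the unit sphere and $U[\delta]$ the closed $\delta$-neighborhood of $U$. Call $F$ \emph{$(\eps,\ell)$-thin} if $|F\cap Q|\le\eps|Q|$ for every cube $Q$ of side $\ell$.

\begin{theorem}\label{thm-up}
Let $\delta_0>0$, $R\ge1$ and $0<\ell\le R^{\frac12-\delta_0}$. If $f\in L^2(\R^n)$ has spectrum in $\Sp[1/R]$ and $F$ is $(\eps,\ell)$-thin, then
$$\int_F|f|^2\d x\le C(n,\delta_0)\,\eps^{\frac1{32n}}\int_{\R^n}|f|^2\d x.$$
\end{theorem}

With an extra factor $R^{o(1)}$, such bounds follow from refined decoupling \cite{GIOW,CIW}, but \eqref{obs} allows no loss. The loss in the $\ell^2$ decoupling theorem \cite{BD} was recently removed for subcritical exponents \cite{LD}. Here we need, in addition, a gain on thin sets (Corollary \ref{cor-dec}). We prove this directly and use no decoupling theorem. The proof borrows the broad--narrow dichotomy of \cite{BG} and the heat flow method of \cite{BCT}.

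The second result is a lower bound. Let
$$w_r(x)=c_nr^{-n}(1+|x|^2/r^2)^{-(n+1)/2}$$
be the Poisson kernel, of integral one. Following Green and Kleinhenz \cite{GK}, for $0\le\alpha\le1$ we consider all boxes, in any orientation, with one side $L_0\lambda^\alpha$ and the other sides $L_0\lambda^{(\alpha-1)/2}$, where $\lambda\ge1$. We call $E$ \emph{$\alpha$-thick} if, for some $L_0,\gamma_0>0$, it has density at least $\gamma_0$ in each of them. Thus $1$-thick means thick.

\begin{theorem}\label{thm-uc}
{\rm(i)} Let $\delta_0,\gamma>0$, $R\ge1$ and $0<r\le R^{\frac12-\delta_0}$. If $f\in L^2(\R^n)$ has spectrum in $\Sp[1/R]$, then for every measurable set $Z$,
$$\int_{\R^n}(w_r*1_Z)|f|^2\d x\le\gamma\int_{\R^n}|f|^2\d x+C(n,\delta_0,\gamma)\int_Z|f|^2\d x.$$
{\rm(ii)} Let $E$ be $\alpha$-thick, $\delta>0$ and $\lambda\ge1$. If $f\in L^2(\R^n)$ has spectrum in $\{\xi:||\xi|-\lambda|\le\lambda^{-\alpha-\delta}\}$, then
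$$\|f\|_{L^2(\R^n)}\le C(n,\delta,L_0,\gamma_0)\|f\|_{L^2(E)}.$$
\end{theorem}

On tori, Burq and Zhu \cite{BZh} reduced observability from a fixed measurable set to an integrability property of free waves. Here the set changes from cube to cube and there is no lattice of frequencies. We use instead outer functions along lines, as in Carleman's formula for Hardy spaces, and an induction on the dimension of a subspace carrying part of the spectrum.

We can now state the main theorem.

\begin{theorem}\label{thm-ob}
Let $n\ge2$ and $s>2$, and assume {\bf(A)}. For a measurable set $E\subset\R^n$ the following are equivalent:
\begin{itemize}
\item[(i)] $E$ is thick;
\item[(ii)] \eqref{obs} holds for some $T>0$;
\item[(iii)] \eqref{obs} holds for every $T>0$.
\end{itemize}
\end{theorem}

By duality, thickness also characterizes exact controllability of \eqref{Sch}, for example of the biharmonic Schr\"odinger equation. For lower orders we obtain the following.

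\begin{theorem}\label{thm-gcc}
Let $n\ge2$ and $s>1$, and assume {\bf(A)}. If $E$ is $\alpha$-thick for some $\alpha<s-1$, then \eqref{obs} holds for every $T>0$. In particular, this is so if $E$ meets every segment of length $L_0$ in a set of length at least $\gamma_0L_0$.
\end{theorem}

The last hypothesis is the geometric control condition; it implies $0$-thickness by Fubini's theorem. So the uniform continuity required in \cite{GK} can be dropped for $s>1$. For $a=0$ and $1\le s\le2$, $(s-1)$-thickness is necessary \cite{GK}, and Theorem \ref{thm-gcc} is sharp up to the endpoint. In particular, a periodic array of separated parallel slabs shows that Theorem \ref{thm-ob} fails for $1\le s<2$. We do not settle the endpoint $\alpha=s-1$, which includes general thick sets for $s=2$.

Throughout, $n\ge2$ and $D=-i\nabla$. We write $A\lesssim B$ for $A\le CB$, where $C$ is independent of the functions, sets and scales involved. Subspaces and hyperplanes pass through the origin.

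Section 2 contains the proof of Theorem \ref{thm-up}, and Section 3 that of Theorem \ref{thm-uc}. Theorems \ref{thm-ob} and \ref{thm-gcc} are proved in Section 4.

\section{Non-concentration bounds}

\subsection{Preliminaries}

In this section functions may take values in a Hilbert space. In \S\S2.1--2.2 the symbols $|G|$, $\int$ and $\|\cdot\|_p$ may refer to any constant multiple of Lebesgue measure, and no constant depends on the multiple. Convolutions and averages keep their usual meaning.

If $u$ has spectrum in $B(\xi_0,C/r)$, a reproducing kernel gives
\begin{equation}\label{bern}
|u|^2+r^2|(D-\xi_0)u|^2\lesssim|u|^2*w_r.
\end{equation}
Call a symbol $\psi$ \emph{$r$-smooth} if $|\partial^j\psi|\le C_jr^{|j|}$ for all $j$. Call a weight $\rho$ \emph{$r$-tempered} if $\rho(x+z)\lesssim(1+|z|/r)^{n+1}\rho(x)$; an example is $w_{r'}*1_Z$ with $r'\ge r$. For such $\rho$, and for $r$-smooth $\psi_i$ with boundedly overlapping supports,
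\begin{equation}\label{orth}
\sum_i\int\rho|\psi_i(D)u|^2\lesssim\int\rho|u|^2,\qquad
\int\rho\Big|\sum_i\psi_i(D)u_i\Big|^2\lesssim\sum_i\int\rho|u_i|^2.
\end{equation}
Indeed, commuting with $x$ shows that between two $r$-cubes at distance $kr$ these operators have norm $O((1+k)^{-M})$ for every $M$.

An $(\eps,\ell)$-thin set $F$ satisfies $w_\ell*1_F\lesssim\eps$, and it has density $O(\eps)$ in every convex body containing a ball of radius comparable to $\ell$.

Fix $0<\beta\le\frac1{16n}$ and define
$$\|\rho\|_{(\beta)}=\sup_G|G|^{-\beta}\int_G|\rho|,\qquad \|v\|_\sharp=\max(\|v\|_2,\|v\|_{4/\beta}).$$
The first is a translation invariant norm. We have
\begin{equation}\label{hold}
\int|v\rho|\lesssim\|\rho\|_{(p)}\|v\|_2^{p}\|v\|_\sharp^{1-p},\qquad p\in\{\beta,\beta/2\}.
\end{equation}
To see this, let $\|v\|_\sharp=1$. Then $|\{|v|>t\}|^p\le\min((\|v\|_2/t)^{2p},t^{-2})$, and we integrate in $t$, splitting at $t=\|v\|_2^{-p}$.

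If $u$ has spectrum in a ball of radius $C/\ell$ and $F$ is $(\eps,\ell)$-thin with $|F|\le1$, then \eqref{bern} and \eqref{hold} give
\begin{equation}\label{low}
\int_F|u|^2\lesssim\int(w_\ell*1_F)|u|^2\lesssim\eps^{\beta/2}\||u|^2\|_{(\beta)}.
\end{equation}

Let $W\ne\{0\}$ be a subspace with orthonormal basis $(e_i)$, and let $\zeta_W$ be the projection of $\zeta$ on $W$. Define
$$\Gamma(\omega,\delta)=\{\zeta:|\zeta_W\cdot\omega|\le\delta\max_i|\zeta\cdot e_i|\},\qquad\Pi(\omega,\delta)=1_{\Gamma(\omega,\delta)}(D).$$
The set $\Gamma(\omega,\delta)$ is symmetric and is a Boolean combination of boundedly many half-spaces. By the M. Riesz theorem, the projections $\Pi(\omega,\delta)$ are uniformly bounded in $\|\cdot\|_\sharp$. Moreover,
\begin{equation}\label{fan}
\omega\in W[\delta],\quad\zeta\in\Gamma(\omega,\delta),\quad\zeta_W\ne0\quad\Longrightarrow\quad\omega\in(W\cap\zeta^\perp)[2\delta].
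\end{equation}

The next lemma is a perturbed Loomis--Whitney inequality, of the same kind as Serre's compensated integrability \cite{Se}.

\begin{lemma}\label{lem-LW}
There is $\delta_1=\delta_1(k)>0$ with the following property. For $1\le i\le k$, let $\rho_i\ge0$ and vector fields $J_i$ be integrable on $\R^k$, with $|J_i-\rho_ie_i|\le\delta_1\rho_i$. Then
$$\|\min_i\rho_i\|_p\lesssim\sum_i(\|\rho_i\|_1+\|\operatorname{div}J_i\|_1),\qquad1\le p\le1+\tfrac1{4k}.$$
\end{lemma}
\begin{proof}
With $h=\operatorname{div}J_i$, put
$$u(y)=-\int_0^\infty e^{-t}h(y-te_i)\d t,\qquad U(y)=\int_\R e^{-|t|}|h(y-te_i)|\d t.$$
Then $\partial_iu=-h-u$ and $|u|,|\partial_iU|\le U$. Adding $u+2U$ to $\rho_i$ and $(u+2U)e_i$ to $J_i$, we may assume $|\operatorname{div}J_i|\le3\rho_i$. We may also assume $\rho_i\not\equiv0$.

Let $\rho_i$ and $J_i$ evolve by the heat equation, which preserves both pointwise conditions. Set $u_i=\nabla\log\rho_i$, $v_i=J_i/\rho_i-e_i$, $X=\sum|u_i|^2$ and $Y=\sum|\nabla v_i|^2$. With $\mathcal L=\partial_t-\Delta$,
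$$\mathcal L\log\rho_i=|u_i|^2,\qquad\mathcal L|v_i|^2=4v_i\cdot(u_i\cdot\nabla)v_i-2|\nabla v_i|^2.$$
Let $q=1/(k-\frac14)$ and $\Psi=\prod_i\rho_i^qe^{-B|v_i|^2}$, where $B\delta_1\le1$. Then
$$\Psi^{-1}\mathcal L\Psi\ge qX+2BY-q^2\Big|\sum u_i\Big|^2-CB\delta_1(X+Y).$$
The Cauchy--Schwarz inequality in each coordinate gives
$$\Big|\sum u_i\Big|^2\le(k-\tfrac12)\Big(X+\sum(u_i\cdot e_i)^2\Big).$$
Since $\operatorname{div}J_i/\rho_i=u_i\cdot(e_i+v_i)+\operatorname{div}v_i$, the last sum is $O(\delta_1^2X+Y+1)$. Also $q-q^2(k-\frac12)>0$. Taking $B$ large and then $\delta_1$ small, we get $\mathcal L\Psi\ge-C\Psi$.

A nonnegative supersolution dominates the heat flow of its earlier values. By Fatou's lemma,
$$\int(\min_i\rho_i(0))^{kq}\lesssim\int\Psi(1)\lesssim\Big(\sum\|\rho_i\|_1\Big)^{kq}.$$
As $kq\ge1+\frac1{4k}$, interpolation with $L^1$ finishes the proof.
\end{proof}

\subsection{Decoupling on thin sets}

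Fix a large constant $C_0=C_0(n)$. For $N\ge1$, an \emph{$N$-family} consists of $L^2$ functions $f_\theta$, indexed by a $\frac1{2N}$-separated set $\Theta\subset\Sp$, such that $f_\theta$ has spectrum in $B(\theta,C_0/N)\cap\Sp[C_0/N^2]$. Write $f_S=\sum_{\theta\in S}f_\theta$. The family is \emph{normalized} if there is a measure $\nu$ on $\Theta$ of mass at most one with
$$\||f_S|^2\|_{(\beta)}\le\nu(S)\qquad\text{for all }S\subset\Theta.$$
Given a probability density $w$, we may replace $f_\theta(x)$ by the vector $f_\theta(x+\cdot)\in L^2(w)$. This \emph{averaged family} has the same spectra and is normalized by the same $\nu$, and $|f_S|^2$ is replaced by its $w$-average.

\begin{proposition}\label{prop-thin}
There are $C,c>0$ such that the following holds for $0\le d\le n$.

$(\mathrm T_d)$ Let $f$ be a normalized $N$-family with $\Theta\subset W[1/\ell]$, where $\dim W=d$ and $0<\ell\le N$. If $F$ is $(\eps,\ell)$-thin, $\eps\le1$ and $|F|\le1$, then $\int_F|f_\Theta|^2\le C\eps^c$.
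\end{proposition}

We need three lemmas. The first treats sums that give little weight to every hyperplane.

\begin{lemma}\label{lem-light}
There is $K$ with the following property. Let $f,W,\ell$ be as in $(\mathrm T_d)$ with $d\ge1$, and let $r\le\ell$. Suppose $\nu(S\cap L[K/r])\le\kappa$ for every hyperplane $L$ of $W$. Let $G$ be an $(\eps,\ell)$-thin union of $r$-cubes, with $|G|\le A$ and $A\ge1$. Then
$$\int_G|f_S|^2\lesssim A(\kappa+\eps)^{\beta/2}.$$
\end{lemma}
\begin{proof}
Cut $S$ into pieces $\tau$ by a grid of mesh $1/r$, and pick $\theta_\tau\in\tau$. By \eqref{orth} it suffices to bound $\sum_\tau\int v|f_\tau|^2$ with $v=w_r*1_G$. Write $v=v_0+v_1$, where $v_0$ is a smooth low-frequency part and $v_1$ has spectrum in $\{|\zeta|\ge K'/\ell\}$, with $K'$ a large constant. Then $\|v_0\|_\infty\lesssim\eps$ and $\|v_0\|_1\lesssim A$. By \eqref{hold}, $v_0$ contributes $O(A\eps^{\beta/2})$.

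Let $\xi,\xi'$ lie in the spectrum of $f_\tau$, and suppose $\zeta=\xi-\xi'$ satisfies $|\zeta|\ge K'/\ell$. Since $|\zeta-\zeta_W|\lesssim1/\ell$, we have $|\zeta|\le2|\zeta_W|$. Also $\zeta\cdot(\xi+\xi')=O(N^{-2})$, $\xi+\xi'=2\theta_\tau+O(1/r)$ and $\theta_\tau\in W[1/r]$. Hence $\zeta\in\Gamma(\theta_\tau,C/r)$.

So in $\int v_1|f_\tau|^2$ we may replace $v_1$ by $\Pi_\tau v_1$, where $\Pi_\tau=\Pi(\theta_\tau,C/r)$. For $K$ large, \eqref{fan} and Plancherel's theorem give $\sum\nu(\tau)\|\Pi_\tau v_1\|_2^2\le\kappa\|v_1\|_2^2$. We conclude by \eqref{hold} and H\"older's inequality.
\end{proof}

The density of $F$ drops from $1$ to a small value at a scale that depends on the point. The second lemma shows that a substantial part of $F$ shares one such scale.

\begin{lemma}\label{lem-scale}
Assume $(\mathrm T_{d-1})$. There is $C_1$ with the following property. Let $f,W,\ell$ be as in $(\mathrm T_d)$, and let $0<\eps\le\eta\le\frac12$. Suppose $F$ is $(\eps^{C_1},\ell)$-thin, $|F|\le1$ and $\int_F|f_\Theta|^2\ge\eta$. Then there are $r\le\ell$, a grid of $r$-cubes and a set $F'\subset F$ with $|F'|\ge\eta^{C_1}$, whose density in each cube is either $0$ or in $[\eps^{C_1},\eps]$.
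\end{lemma}
\begin{proof}
We will choose an integer $M$ comparable to a power of $1/\eta$, then $\kappa$ and $\eps'\le2^{-n}\eps$ as powers of $\eps$, and finally $C_1$. Subdivide a grid of $\ell$-cubes dyadically. For a.e.\ $x\in F$, let $r_1(x)$ and $r_2(x)$ be the sides of the largest dyadic cubes containing $x$ in which $F$ has density at least $\eps$ and $\eps'$, respectively. Then $2r_1\le r_2<\ell$. Put $X_r=\{x\in F:r_1<r\le r_2\}$.

Suppose $|X_r|\ge M^{-2}$ for some dyadic $r$. The set $X_r$ is the part of $F$ in certain $r$-cubes. These have total measure at most $1/\eps'$, and $F$ has density less than $\eps$ in each. Discarding those with density less than $\eps'M^{-2}/2$, we obtain $F'$.

Now suppose $|X_r|<M^{-2}$ for all $r$. We derive a contradiction. The function $r_1$ takes each value on a set of measure less than $M^{-2}$. So there are dyadic scales $\ell_0<\dots<\ell_J=\ell$, with $J\le M$, such that $\{r_1<\ell_0\}$ and each $\{\ell_{j-1}\le r_1<\ell_j\}$ have measure at most $2/M$. The sets
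$$F_j=\{\ell_{j-1}\le r_1\le r_2<\ell_j\}$$
cover $F$ up to measure $3/M$. Let $G_j$ be the union of the cubes defining $r_1(x)$ for $x\in F_j$. It is a union of $\ell_{j-1}$-cubes, it is $(C\eps'/\eps,\ell_j)$-thin, and $|G_j|\le1/\eps$. The set $F_j$ is $(C\eps',\ell_j)$-thin.

Put $S_J=\emptyset$. Obtain $S_{j-1}$ from $S_j$ by adjoining sets $\Theta\cap L[K/\ell_{j-1}]$, with $L$ a hyperplane of $W$, as long as one of them adds $\nu$-mass greater than $\kappa$. At most $1/\kappa$ sets are adjoined in all. On $F_j$ write
$$f_\Theta=f_{S_j}+f_{S_{j-1}\setminus S_j}+f_{\Theta\setminus S_{j-1}}.$$
The set $S_j$ splits into at most $1/\kappa$ sets, each contained in some $L[K/\ell_j]$, so $(\mathrm T_{d-1})$ applies to the first term. The second contributes at most $\nu(S_{j-1}\setminus S_j)|F_j|^\beta$. Lemma \ref{lem-light} applies to the third. Summing in $j$,
$$\eta\lesssim M\kappa^{-2}(\eps')^c+M^{-\beta}+M\eps^{-1}(\kappa+\eps'/\eps)^{\beta/2}.$$
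This is false for suitable $M,\kappa,\eps'$.
\end{proof}

For the third lemma, let $\sigma(\omega_1,\dots,\omega_k)=\min_{|y|=1}|\sum y_i\omega_i|$, and let $A_0$ be a large dimensional constant. Suppose
\begin{equation}\label{frame}
\omega_i\in\Sp,\qquad\sigma:=\sigma(\omega_1,\dots,\omega_k)\ge A_0b,\qquad1/b\le r\le N.
\end{equation}
Let $Q$ be a parallelepiped comparable, up to dimensional constants, to a translate of the convex body
$$\mathcal E=\Big\{\frac r\sigma\sum y_i\omega_i+z:|y_i|\le1,\ |z|\le r\Big\}.$$
Let $w_Q$ be the probability density obtained from $w_1$ by an affine map taking $[-1,1]^n$ to $Q$. It is $r$-tempered. Write $\langle\rho\rangle_Q$ for the $w_Q$-average of $\rho$. Choose $\chi$, an affine image of a fixed Schwartz function, with spectrum in the polar of $\mathcal E$ and $|\chi|\ge1$ on $Q[r]$.

\begin{lemma}\label{lem-cell}
Let $\theta_i\in\Sp\cap B(\omega_i,b)$ and $V=\operatorname{span}(\theta_1,\dots,\theta_k)$. Let $h_i$ be the sum of an $N$-family with index set in $B(\omega_i,b)$, and put $h_i^*(x)=\int_{V^\perp}|\chi h_i|^2(x+rz)\d z$. Then
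$$\frac1{|Q|}\int_Q(\min_ih_i^*)^{1+4\beta}\lesssim\Big(\sum_i\langle|h_i|^2\rangle_Q\Big)^{1+4\beta}.$$
\end{lemma}
\begin{proof}
We have $\sigma(\theta_1,\dots,\theta_k)\ge\sigma/2$. In the coordinates $x=\frac r\sigma\sum y_l\theta_l+rz$, $z\in V^\perp$, the set $Q$ is comparable to a unit cube. Thus $h_i^*=\rho_i(y)$, with $\|\rho_i\|_{L^1(\R^k)}\lesssim\langle|h_i|^2\rangle_Q$.

By \eqref{frame}, the spectrum of $g=\chi h_i$ lies in
$$\{|\xi-\theta_i|\le Cb,\ ||\xi|^2-1|\le C\sigma/r\}.$$
Let $J_i(y)$ be the coordinate vector, in the basis $(\theta_l)$, of the current $\operatorname{Im}\int_{V^\perp}\langle\nabla_Vg,g\rangle\d z$. The Laplacian of $V^\perp$ is symmetric, so
$$\operatorname{div}_yJ_i=\frac r\sigma\operatorname{Im}\int_{V^\perp}\langle(\Delta+1)g,g\rangle\d z,\qquad\|\operatorname{div}_yJ_i\|_1\lesssim\|\rho_i\|_1.$$
View $g$ as a Hilbert space valued function on $V$, and let $w$ be the Poisson kernel of $V$ at scale $1/b$. By \eqref{bern}, $\rho_i\lesssim\rho_i*w$ and $|J_i-\rho_ie_i|\lesssim(b/\sigma)\rho_i*w$. Since $w*w\lesssim w$, Lemma \ref{lem-LW} applies to $\rho_i*w$ and $J_i*w$ when $A_0$ is large.
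\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{prop-thin}}]
For $d=0$ and $\Theta\neq\emptyset$ we have $\ell\le1$, and \eqref{low} applies. Assume $(\mathrm T_{d-1})$. We prove the following by downward induction on $k$.

\smallskip
$(\mathrm P_k)$ \emph{There is $p_k$ with this property. Let $\sigma(\omega_1,\dots,\omega_k)\ge A_0b$. Let $f^1,\dots,f^k$ be the sums of normalized $N$-families with index sets $\Theta_i\subset W[1/\ell]\cap B(\omega_i,b)$. Let $\eta\le\frac12$, and let $F$ be $(\eta^{p_k},\ell)$-thin with $|F|\le1$. If $|f^i|^2\ge\eta$ on $F$ for all $i$, then $|F|\le\eta$.}
\smallskip

The statement $(\mathrm P_{n+1})$ is vacuous. Also $(\mathrm P_1)$ implies $(\mathrm T_d)$: after splitting $\Theta$ among caps of radius $1/A_0$, it gives $\int_F|f_\Theta|^2\lesssim\eta+\eta^\beta$ for $(\eta^{p_1},\ell)$-thin $F$.

Assume $(\mathrm P_{k+1})$, and suppose that $|F|>\eta$ in $(\mathrm P_k)$. We take $\eps$ to be a large power of $\eta$, then $\delta$ a large power of $\eps$, and then $p_k$ large. The exponents $C$ below do not depend on these choices.

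\emph{Step 1: a scale.} Lemma \ref{lem-scale}, applied to $f^1$, gives $r$ and $F'$ with $|F'|\ge\eta^C$. If $r<1/b$, then \eqref{low} gives $\eta^C\lesssim\eps^{\beta/2}$, which is false. So \eqref{frame} holds. Tile $\R^n$ by translates $Q$ of a parallelepiped comparable to $\mathcal E$. The density $\pi_Q$ of $F'$ in $Q$ satisfies $\pi_Q\lesssim\eps$.

\emph{Step 2: a cell.} Cut each $\Theta_i$ into pieces $\tau$ by a grid of mesh $1/r$, omit those with $\nu(\tau)=0$, and pick $\theta_\tau\in\tau$. Put
$$\mu_Q(\tau)=\langle|f_\tau|^2\rangle_Q,\qquad g_Q=\sum_\tau\mu_Q(\tau).$$
We regard quantities indexed by $Q$ as step functions. Then $\mu_Q(\tau)$ is comparable to the squared norm of the sum of an averaged family, so $\|\mu_Q(\tau)\|_{(\beta)}\lesssim\nu(\tau)$. The cells with $\pi_Q\ge2^{-l}$ have total measure at most $2^l$. Also $\|\rho\|_{(\beta)}\le1$ implies $|\{\rho>t\}|\le t^{-1/(1-\beta)}$. These two facts give
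$$\int_{F'}g_Q\pi_Q^{2\beta-1}\lesssim1,\qquad\int_{F'}\sum_\tau\nu(\tau)^{-\beta}\mu_Q(\tau)^{1+\beta}\lesssim1.$$

Call $\tau$ \emph{present} in $Q$ if $\mu_Q(\tau)\ge\delta\nu(\tau)$. Call $(\tau_0,\dots,\tau_k)$ \emph{transversal} if $\sigma(\theta_{\tau_0},\dots,\theta_{\tau_k})\ge A_0\sqrt n/r$. For such a tuple, apply $(\mathrm P_{k+1})$ to the averaged families indexed by $\tau_i$, divided by $\nu(\tau_i)^{1/2}$. It shows that the part of $F'$ where all the $\tau_i$ are present has measure at most $\delta$. Integrate this against $\nu^{\otimes(k+1)}$.

By Chebyshev's and H\"older's inequalities, there is a cell $Q$ with $\pi_Q>0$ such that
\begin{gather}
g_Q^{1+4\beta}\le\eta^{-C}\pi_Q^{(1-2\beta)(1+4\beta)}\le\eta^{-C}\pi_Q^{1+\beta},\label{Q1}\\
\mu_Q(S)\le\eta^{-C}\nu(S)^{\beta/2}\quad\text{for every collection $S$ of pieces},\label{Q2}\\
\nu^{\otimes(k+1)}\{\text{transversal tuples of present pieces}\}\le\eta^{-C}\delta.\label{Q3}
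\end{gather}

\emph{Step 3: a first bound for $\pi_Q$.} Let $h_i$ be the averaged version of $f^i$ over the ball of radius $2\sqrt n\,r$. The lower density bound for $F'$ gives $|h_i|^2\ge\eps^C$ on $F'[r]$. Take $\theta_i=\omega_i$ in Lemma \ref{lem-cell}. Then $h_i^*\ge\eps^C$ on $F'\cap Q$, and $\langle|h_i|^2\rangle_Q\lesssim g_Q$ by \eqref{orth}. With \eqref{Q1} we get $\eps^C\pi_Q\le\eta^{-C}\pi_Q^{1+\beta}$. Thus $\pi_Q\ge\eps^C$.

\emph{Step 4: an improved bound.} By \eqref{orth}, the pieces of $\Theta_i$ have total $\mu_Q$-mass at least $c\eta\pi_Q\ge\eps^C$. The pieces that are not present have $\mu_Q$-mass at most $k\delta$. By \eqref{Q2}, the present pieces of each $\Theta_i$ have $\nu$-mass at least $\eps^C$.

By \eqref{Q3} and Fubini's theorem we can now fix $\tau_i\subset\Theta_i$, $1\le i\le k$, so that the present pieces $\tau_0$ completing a transversal tuple have $\nu$-mass at most $\eps^{-C}\delta$. The collection $S$ of all $\tau_0$ completing a transversal tuple then satisfies
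$$\mu_Q(S)\le k\delta+\eps^{-C}\delta^{\beta/2}.$$
For our choice of $\delta$ this is much smaller than $\eta\pi_Q$. Let $h_i$ now be the sum of the $f_\tau$ with $\tau\subset\Theta_i$ and $\tau\notin S$. By \eqref{orth}, $\langle|f^i-h_i|^2\rangle_Q\lesssim\mu_Q(S)$. So $\min_i|h_i|^2\ge\eta/4$ on half of $F'\cap Q$.

Put $\theta_i=\theta_{\tau_i}$ and $V=\operatorname{span}(\theta_1,\dots,\theta_k)$. Any $\theta\in\bigcup\Theta_i$ can be written as $\sum c_l\theta_l+\theta^\perp$, with $\theta^\perp\in V^\perp$, $|c|\le2$ and $|\theta^\perp|\le2b$. It follows that $\sigma(\theta,\theta_1,\dots,\theta_k)\gtrsim|\theta^\perp|$. Hence the spectrum of $\chi h_i$ lies in $V[C/r]$, and Bernstein's inequality on $V^\perp$ gives $|h_i|^2\lesssim h_i^*$ on $Q$.

Lemma \ref{lem-cell} and \eqref{Q1} now give $\eta^C\pi_Q\le\eta^{-C}\pi_Q^{1+\beta}$, that is, $\pi_Q\ge\eta^C$. This contradicts $\pi_Q\lesssim\eps$.
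\end{proof}

\begin{corollary}\label{cor-dec}
There is $c_1=c_1(n,\beta)>0$ such that, for every $N$-family and every $(\eps,N)$-thin set $F$ with $\eps\le1$,
$$\int_F|f_\Theta|^2\lesssim\eps^{c_1}|F|^\beta\sum_\theta\||f_\theta|^2\|_{(\beta)}.$$
In particular, $\||f_\Theta|^2\|_{(\beta)}\lesssim\sum_\theta\||f_\theta|^2\|_{(\beta)}$.
\end{corollary}
\begin{proof}
Put $\mathcal D(S)=\sum_{\theta\in S}\||f_\theta|^2\|_{(\beta)}$. Let $A<\infty$ be the least constant with $\||f_S|^2\|_{(\beta)}\le A\mathcal D(S)$ for all $S$. After normalizing the measure so that $|F|=1$, $(\mathrm T_n)$ gives
$$\int_F|f_S|^2\lesssim A\eps^{c_1}|F|^\beta\mathcal D(S).$$
It remains to bound $A$. Given $G$, let $G^+$ be the union of the $N$-cubes of a grid in which $G$ has density greater than $\eps$. Then $G\setminus G^+$ is $(C\eps,N)$-thin and $|G^+|\le|G|/\eps$. By \eqref{orth},
$$\int_{G^+}|f_S|^2\lesssim\sum_{\theta\in S}\int_{G^+}|f_\theta|^2*w_N\le\eps^{-\beta}|G|^\beta\mathcal D(S).$$
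Thus $A\le C\eps^{c_1}A+C\eps^{-\beta}$, and we take $\eps$ small.
\end{proof}

\subsection{Proof of Theorem \ref{thm-up}}

We return to Lebesgue measure and fix $R$. Let $A_\beta(b,\ell)$ be the least constant $A\ge1$ such that
$$\int_F|f|^2\le A\eps^\beta\|f\|_2^2$$
for all $\eps>0$, all $(\eps,\ell)$-thin $F$, and all $f$ with spectrum in $\Sp[1/R]\cap B(\omega,b)$ for some $\omega\in\Sp$.

Take such an $f$, and let $2\le N\le R^{1/2}$ and $1/N\le b\le1$. Cut its spectrum into disjoint sets contained in balls $B(\theta,1/N)$, with $\frac1{2N}$-separated centers $\theta\in\Sp$. This gives $f=\sum f_\theta$. Tile $\R^n$ by boxes $P$ with side $N^2$ along $\omega$ and other sides $bN^2$. Let $\chi_P$ be affine images of a fixed Schwartz function, with $|\chi_P|\ge1$ on $3P$ and spectrum in the dual box. Then $(\chi_Pf_\theta)_\theta$ is an $N$-family for each $P$.

\begin{lemma}\label{lem-plank}
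If $\beta<\beta'<1$, then
$$\sum_{P,\theta}|P|^\beta\||\chi_Pf_\theta|^2\|_{(\beta)}\lesssim A_{\beta'}(1/N,bN^2)\|f\|_2^2.$$
\end{lemma}
\begin{proof}
Write $A=A_{\beta'}(1/N,bN^2)$, and fix $\theta$ and $l\ge0$. Take sets $G_P$ with $|G_P|\le2^{-l}|P|$. The function $v=\sum_P|\chi_P|^21_{G_P}$ is bounded, and its mean on every translate of $P$ is $O(2^{-l})$.

Let $v'$ be the convolution of $v$ in the direction $\theta$ with the one-dimensional Poisson kernel at scale $N^2$. Its mean on every cube of side $bN^2$ is $O(2^{-l})$. So $\{v'>t\}$ is $(C2^{-l}/t,bN^2)$-thin. On the spectrum of $f_\theta$ we have $|\xi\cdot\theta-1|\lesssim N^{-2}$. By the one-dimensional form of \eqref{bern},
$$\sum_P\int_{G_P}|\chi_Pf_\theta|^2\lesssim\int v'|f_\theta|^2\lesssim A\|f_\theta\|_2^2\int_0^C(2^{-l}/t)^{\beta'}\d t\lesssim A2^{-l\beta'}\|f_\theta\|_2^2.$$
Take the supremum over the $G_P$, multiply by $2^{l\beta}$, and sum in $l$ and $\theta$. Sets larger than $P$ contribute at most $\sum_{P,\theta}\|\chi_Pf_\theta\|_2^2\lesssim\|f\|_2^2$.
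\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm-up}}]
Let $\beta_0=\frac1{32n}$ and $c_1=c_1(n,\beta_0)$; we may assume $c_1\le\beta_0$. Put $\beta_j=\beta_0+jc_1/3$ for $j=1,2,3$, and $X=b\ell$. If $X\le4$, then $A_\beta(b,\ell)\lesssim1$ by \eqref{bern}.

Let $X\ge4$, $b\le1$ and $\ell^2\le R$. If $F$ is $(\eps,\ell)$-thin and $bN^2\ge\ell$, then $|F\cap P|\lesssim\eps|P|$. Apply Corollary \ref{cor-dec} on each $F\cap P$, and then Lemma \ref{lem-plank}. With $N=\sqrt{\ell/b}$ we get
\begin{equation}\label{rec1}
A_\beta(b,\ell)\lesssim A_{\beta'}(b/\sqrt X,\ell),\qquad\beta<\beta'\le\beta_3.
\end{equation}
With $N=\ell$ we also gain the factor $\eps^{c_1}$, so that
\begin{equation}\label{rec2}
A_{\beta_3}(b,\ell)\lesssim A_{\beta_1}(1/\ell,X\ell).
\end{equation}
The trivial bound $\int_F|f|^2\le\|f\|_2^2$ gives $A_{\beta_2}\le A_{\beta_3}^{\beta_2/\beta_3}$. So, if $X^2\ell^2\le R$, \eqref{rec2} and \eqref{rec1} yield
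$$A_{\beta_2}(b,\ell)\le C\,A_{\beta_2}\Big(\frac1{\ell\sqrt X},X\ell\Big)^{\beta_2/\beta_3}.$$
This step replaces $X$ by $\sqrt X$ and $\ell$ by $X\ell$. Iterate it until $X\le4$. The second argument never exceeds the initial value of $X^2\ell$, and $\beta_2/\beta_3<1$. Therefore
\begin{equation}\label{rec3}
A_{\beta_2}(b,\ell)\lesssim1\qquad\text{whenever }X^4\ell^2\le R.
\end{equation}

Finally let $\ell\le R^{1/2-\delta_0}$, and choose $j$ with $2^{-j}\le\delta_0$. Starting from $b=1$, apply \eqref{rec1} at most $j$ times, with exponents increasing from $\beta_0$ to $\beta_2$. We reach either $X\le4$ or $X=\ell^{2^{-j}}$, and in the second case \eqref{rec3} applies. So $A_{\beta_0}(1,\ell)\le C(n,\delta_0)$. Covering the sphere by unit balls completes the proof, the case of bounded $R$ being \eqref{bern}.
\end{proof}

\section{Quantitative unique continuation for functions with spectrum near a sphere}

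From now on functions are scalar and $\beta=\frac1{64n}$. For a measurable set $Z$ put
$$\cA(r,h)=\int(w_r*1_Z)|h|^2,\qquad\cA(0,h)=\int_Z|h|^2.$$
We begin with a local form of \eqref{LS}.

\begin{lemma}\label{lem-rem}
If $u$ has spectrum in a ball of radius $K/r$ and $\gamma>0$, then $\cA(r,u)\le\gamma\|u\|_2^2+C(n,K,\gamma)\cA(0,u)$.
\end{lemma}
\begin{proof}
We may assume that $r=1$ and that the ball is centered at $0$. The part of $w_1$ outside $B(0,A)$ contributes $O(\|u\|_2^2/A)$. So it suffices to prove, for fixed $A,\gamma$ and each unit cube $Q$ with center $x_Q$, that
$$|Z\cap Q|\int_{Q[A]}|u|^2\le\gamma\,(|u|^2*w_1)(x_Q)+C\int_{Z\cap Q}|u|^2.$$
By \eqref{bern}, the functions with $(|u|^2*w_1)(x_Q)=1$ form a normal family of entire functions. If no $C$ worked, a limit would be a nonzero entire function vanishing on a subset of $Q$ of positive measure.
\end{proof}

In the next two lemmas and in Proposition \ref{prop-loc}, the measure is again any multiple of Lebesgue measure, and $|Z|\le1$. Call a family of functions \emph{uniformly precompact} if, for each $\delta>0$, it is covered by $L^2$ balls of radius $\delta$ whose number is bounded independently of $Z$ and of all scales.

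\begin{lemma}\label{lem-outer}
Let $\gamma,y>0$ and $\varphi_0\in C_c^\infty(-C_2,C_2)$. For $\omega\in\Sp$ put $z_\omega=\varphi_0(y\,\omega\cdot D)1_Z$. There is a uniformly precompact family $(\tilde z_\omega)$ such that
$$|\tilde z_\omega|\le\gamma+C1_Z,\qquad\|\tilde z_\omega\|_2\le C,$$
and $z_\omega-\tilde z_\omega$ has spectrum in $\{y\,\omega\cdot\zeta\ge C_2\}$. All bounds depend only on $n,\gamma,C_2$ and $\|\varphi_0\|_{C^2}$.
\end{lemma}
\begin{proof}
Take $\varphi_2\in C_c^\infty(\R)$ equal to $1$ on $[-C_2,C_2]$. For large $M$ define
$$u_\omega=(1+\operatorname{sgn}(\omega\cdot D))1_Z,\qquad q_\omega=\varphi_2(y\,\omega\cdot D)(z_\omega e^{-Mu_\omega}),\qquad\tilde z_\omega=e^{Mu_\omega}q_\omega.$$
Here $\operatorname{Re}u_\omega=1_Z$. On almost every line parallel to $\omega$, the functions $e^{\pm Mu_\omega}$ are boundary values of bounded holomorphic functions in the upper half-plane. The spectral assertion follows from
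$$z_\omega-\tilde z_\omega=e^{Mu_\omega}(z_\omega e^{-Mu_\omega}-q_\omega).$$

For the bounds it suffices to show that $\|q_\omega\|_\infty\to0$ uniformly as $M\to\infty$. Work on one line, with $y=1$, at the origin, and along a sequence of data with $M\to\infty$. A subsequence of the functions $z_\omega$ converges locally uniformly. If the limit is zero, then $q_\omega(0)\to0$. Otherwise $Z$ has length bounded below in a fixed interval. Then $e^{-Mu_\omega}$, which is bounded by $1$, tends to zero in the half-plane, and hence weak-$*$ on the line. Again $q_\omega(0)\to0$.

For a probability measure $m$ on $\R^n$, the indicators of affine half-spaces are covered by at most $C(n,\delta)$ balls of radius $\delta$ in $L^2(m)$ \cite{Du}. A function $\varphi$ of bounded variation is uniformly close to a step function with boundedly many steps. Taking $m$ proportional to $|\widehat v|^2\d\zeta$, we see that $(\varphi(y\,\omega\cdot D)v)_\omega$ is uniformly precompact when $\|v\|_2\lesssim1$. Hence these multipliers preserve bounded uniformly precompact families. The pointwise operations defining $\tilde z_\omega$ are Lipschitz on the relevant ranges, so they preserve such families too.
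\end{proof}

To an $N$-family $(h_\theta)$ with sum $h$ we now attach the measure
$$\nu(\{\theta\})=\||h_\theta|^2\|_{(\beta)}+\|h_\theta\|_2^2,$$
of total mass $|\nu|$. An $N$-smooth multiplier $\psi(D)$ acts on each $h_\theta$ by convolution with a kernel of bounded $L^1$ norm. So $(\psi(D)h_\theta)$ is an $N$-family whose measure is at most $C\nu$ and is carried by $(\operatorname{supp}\psi)[C_0/N]$. By Corollary \ref{cor-dec},
\begin{equation}\label{piece}
\||\psi(D)h|^2\|_{(\beta)}+\|\psi(D)h\|_2^2\lesssim\nu\big((\operatorname{supp}\psi)[C_0/N]\big).
\end{equation}

The following lemma passes smallness from $h$ to its part near a subspace.

\begin{lemma}\label{lem-flat}
Given $K_0$ and $\gamma>0$, there are $K$ and $C_\gamma$ with the following property. Let $0<r\le r_*\le N$ and $W\ne\{0\}$. Suppose $\nu(L[K/r])\le\kappa$ for every hyperplane $L$ of $W$. If $\psi$ is $r_*$-smooth and supported in $W[K_0/r_*]$, then
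\begin{equation}\label{flat}
\cA(r_*,\psi(D)h)\le\gamma|\nu|+C_\gamma\big(\cA(r,h)+\kappa\big).
\end{equation}
\end{lemma}
\begin{proof}
If $r\le K$ then $|\nu|\le\kappa$, so assume $r>K$. Call a quantity \emph{admissible} if, for every $\gamma$, its modulus is bounded as in \eqref{flat} for suitable $K$ and $C_\gamma$.

\emph{Step 1: reduction to caps.} Let $\omega$ run through a maximal $1/r_*$-separated subset of $W\cap\Sp$. Put $\lambda_\omega(\xi)=r_*^2(1-\omega\cdot\xi)$ and $\mu_\omega(\zeta)=r_*^2\,\omega\cdot\zeta$. On the spectrum of $h$,
\begin{equation}\label{convex}
\lambda_\omega(\xi)=\tfrac12r_*^2|\xi-\omega|^2+O(1),\qquad\lambda_\omega(\xi)-\lambda_\omega(\xi')=\mu_\omega(\xi'-\xi).
\end{equation}
Let $u_\omega=\varphi(\lambda_\omega(D))h$, where $\varphi\in C_c^\infty(\R)$ is real and equals $1$ on a large interval. Then $\psi(D)h=\sum\psi_\omega(D)u_\omega$, with $r_*$-smooth $\psi_\omega$ of bounded overlap. By \eqref{orth} and Lemma \ref{lem-rem}, it suffices to show that $\sum_\omega\int_Z|u_\omega|^2$ is admissible.

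\emph{Step 2: separation of variables.} Write $\varphi(\lambda)=\int k(t)e^{it\lambda}\d t$. Let $\varphi_1\in C_c^\infty(\R)$ be even and equal to $1$ on $\operatorname{supp}\varphi-\operatorname{supp}\varphi$. The second identity in \eqref{convex} gives
$$\int_Z|u_\omega|^2=\int k(t)\Big(\int z_\omega\bar hv_\omega\Big)\d t,$$
where
$$z_\omega=\varphi_1(\mu_\omega(D))e^{-it\mu_\omega(D)}1_Z,\qquad v_\omega=e^{it\lambda_\omega(D)}u_\omega.$$
Since $z_\omega$ has spectrum in $\{|\mu_\omega|\le C\}$, we may replace $h$ in the inner integral by its smooth localization $h_\omega$ to $B(\omega,C/r_*)$. Also $|z_\omega|\lesssim1$. So $\sum_\omega|\int z_\omega\bar hv_\omega|\lesssim|\nu|$, uniformly in $t$. It is therefore enough to show that $\sum_\omega\int z_\omega\bar hv_\omega$ is admissible, uniformly for $t$ in a bounded interval.

\emph{Step 3: one direction for each cluster.} Group the $\omega$ into clusters $B$ by a grid of mesh $1/r$, and pick $\omega_B\in B$. Let $h_B$ be the smooth localization of $h$ to $B(\omega_B,C/r)$. Let $\nu_B$ be the $\nu$-mass of a fixed dilate of this ball, so that $\sum\nu_B\lesssim|\nu|$. Put $\Pi_B=\Pi(\omega_B,K/4)$. For large $K$, \eqref{fan} gives
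\begin{equation}\label{LLN}
\sum_B\nu_B\|\Pi_Bv\|_2^2\lesssim\kappa\|v\|_2^2\qquad(v\in L^2).
\end{equation}
For $\omega\in B$ we have $\omega-\omega_B\in W$, and hence
\begin{equation}\label{same}
\mu_\omega(\zeta)=(1+O(1/K))\,\mu_{\omega_B}(\zeta)\qquad\text{for }\zeta\notin\Gamma(\omega_B,K/4).
\end{equation}
Thus $z_B'=(1-\Pi_B)z_{\omega_B}$ also has spectrum in $\{|\mu_\omega|\le C\}$, and
$$\|z_\omega-z_B'\|_2\lesssim\|\Pi_B1_Z\|_2+(1+|t|)/K,\qquad\|z_\omega-z_B'\|_\sharp\lesssim1.$$
By the Cauchy--Schwarz inequality and \eqref{piece},
$$\|\bar h_\omega v_\omega\|_{(\beta/2)}\le\||h_\omega|^2\|_{(\beta)}^{1/2}\|v_\omega\|_2\lesssim\nu(B(\omega,C/r_*)).$$
Now use \eqref{hold}, \eqref{LLN} and the inequality
\begin{equation}\label{young}
x^{\beta/2}\le\delta^{\beta/2}+\delta^{-2}x^2\qquad(x\ge0,\ 0<\delta\le1).
\end{equation}
They show that replacing $z_\omega$ by $z_B'$ causes an admissible error. We are left with
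$$\sum_B\int z_{\omega_B}(1-\Pi_B)\Phi_B,\qquad\Phi_B=\bar h_B\sum_{\omega\in B}v_\omega.$$
Here $\|\sum_{\omega\in B}v_\omega\|_2^2\lesssim\nu_B$, so $\|\Phi_B\|_1+\|\Phi_B\|_{(\beta/2)}\lesssim\nu_B$.

\emph{Step 4: the outer function.} By \eqref{convex}, $\bar h_Bv_\omega$ has spectrum in $\{\mu_\omega\ge-C\}$. By \eqref{same}, $(1-\Pi_B)\Phi_B$ has spectrum in $\{\mu_{\omega_B}\ge-C_2\}$, with $C_2$ independent of $K$. Apply Lemma \ref{lem-outer} with $y=r_*^2$, enlarging $C_2$ if necessary. Then
$$\int z_{\omega_B}(1-\Pi_B)\Phi_B=\int\tilde z_{\omega_B}\Phi_B-\int(\Pi_B\tilde z_{\omega_B})\Phi_B.$$
The first term is at most $C\gamma\nu_B+C_\gamma\nu_B^{1/2}\cA(0,h_B)^{1/2}$ in modulus. Its sum is admissible, because $\sum_B\cA(0,h_B)\lesssim\cA(r,h)$ by \eqref{bern} and \eqref{orth}.

The second term is at most $C_\gamma\nu_B\|\Pi_B\tilde z_{\omega_B}\|_2^{\beta/2}$ in modulus. Approximate $\tilde z_{\omega_B}$ by a member of a $\delta$-net of bounded size, and apply \eqref{young} and \eqref{LLN} to each member. The sum is at most $C_\gamma\delta^{\beta/2}|\nu|+C_{\gamma,\delta}\kappa$, which is admissible.
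\end{proof}

\noindent In the proof just given, the apertures of $\Gamma$ and $\Pi$ are written in units of the mesh $1/r$. Thus $\Gamma(\omega_B,K/4)$ stands there for $\{\zeta:|\zeta\cdot\omega_B|\le\frac K{4r}\max_i|\zeta\cdot e_i|\}$.

\begin{proposition}\label{prop-loc}
Let $P$ be a box with sides at least $N$, and normalize the measure by $|P|=1$. If $Z\subset P$, and $h$ is the sum of an $N$-family with measure $\nu$, then for every $\gamma>0$,
$$\cA(N,h)\le\gamma|\nu|+C(n,\gamma)\cA(0,h).$$
\end{proposition}
\begin{proof}
We have $\cA(N,h)\lesssim|\nu|$. So it suffices to consider a sequence of data with $|\nu|=1$, $|Z|>0$ and $\cA(0,h)\to0$, and to show that $\cA(N,h)\to0$. We prove the following by induction on $d$; the case $d=n$, $\psi=1$, $r_*=N$ is what we need.

\smallskip
$(\mathrm H_d)$ \emph{Let $\dim W=d$ and $0<r_*\le N$, and let $\psi$ be $r_*$-smooth and supported in $W[K_0/r_*]$. These may vary along the sequence, with $K_0$ and the smoothness constants fixed. Then $\cA(r_*,\psi(D)h)\to0$.}
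\smallskip

First note that, for $g=\psi(D)h$ with $\psi$ $N$-smooth,
\begin{equation}\label{down}
0\le r\le r'\le N,\quad\cA(r',g)\to0\quad\Longrightarrow\quad\cA(r,g)\to0.
\end{equation}
Indeed, let $v$ be the restriction of $w_r*1_Z$ to $\{w_{r'}*1_Z\le\delta\}$. Then $\cA(r,g)\le\delta^{-1}\cA(r',g)+\int v|g|^2$. Summing over $r'$-cubes gives $\int v\lesssim\int\min(\delta,w_{r'}*1_P)$, which tends to zero with $\delta$, uniformly. Now apply \eqref{hold} and \eqref{piece}.

If $d=0$, then either $\psi(D)h=0$ or $r_*$ is bounded. So $(\mathrm H_0)$ follows from \eqref{orth} and Lemma \ref{lem-rem}.

Assume $(\mathrm H_{d-1})$. Fix $\gamma>0$ and take $K$ from Lemma \ref{lem-flat}. Fix also an integer $M$ and $\kappa>0$. The function $r\mapsto\|w_r*1_Z\|_2^2$ is continuous and decreasing. Choose $0=r_0<\dots<r_M=r_*$ so that its increments are equal. Since $\widehat{w_r}=e^{-r|\xi|}$,
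\begin{equation}\label{incr}
\|(w_{r_j}-w_{r_{j+1}})*1_Z\|_2^2\le1/M.
\end{equation}

We define sets $U_M\subset\dots\subset U_1$. To obtain $U_j$, start from $U_{j+1}[4C_0/r_{j+1}]$, or from the empty set if $j=M$. Adjoin slabs $L[K/r_j]$, with $L$ a hyperplane of $W$, as long as one of them adds mass greater than $\kappa$. At most $1/\kappa$ slabs are used in all. Put $U_0=U_{-1}=\R^n$.

Let $\chi_0=1$. For $j\ge1$, let $\chi_j$ be $r_j$-smooth, equal to $1$ on $U_j[2C_0/r_j]$ and supported in $U_j[3C_0/r_j]$. Put $h_j=(\chi_j-\chi_{j+1})(D)h$ for $0\le j<M$. Its family has measure at most $C\nu|_{\Omega_j}$, where $\Omega_j=U_{j-1}\setminus U_{j+1}$. Each point lies in at most two of the sets $\Omega_j$.

For $j\ge1$, the support of $\chi_j$ lies within $C(K,M)/r_j$ of at most $1/\kappa$ hyperplanes of $W$. A partition of unity and $(\mathrm H_{d-1})$ give $\cA(r_j,\chi_j(D)h)\to0$. For $j=0$ this is our hypothesis. With \eqref{down} we obtain $\cA(r_j,h_j)\to0$. By \eqref{incr}, \eqref{hold} and \eqref{piece},
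$$\cA(r_{j+1},h_j)\le CM^{-\beta/2}\nu(\Omega_j)+o(1).$$
By construction, $\nu(\Omega_j\cap L[K/r_{j+1}])\le\kappa$ for every hyperplane $L$ of $W$. Lemma \ref{lem-flat}, applied to $h_j$ with $r=r_{j+1}$, gives
$$\cA(r_*,\psi(D)h_j)\le(C\gamma+C_\gamma M^{-\beta/2})\nu(\Omega_j)+C_\gamma\kappa+o(1).$$
We sum using \eqref{orth}, and add the remaining term $\psi(D)\chi_M(D)h$, whose contribution tends to zero. This yields
$$\limsup\cA(r_*,\psi(D)h)\le C\gamma+C_\gamma M^{-\beta/2}+C_\gamma M\kappa.$$
Let $\kappa\to0$, then $M\to\infty$, and then $\gamma\to0$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm-uc}}]
(i) We use Lebesgue measure. First let $f$ have spectrum in $\Sp[1/R]\cap B(\omega,b)$. Suppose $N\ge2$, $1/N\le b\le1$ and $bN^2\le R^{(1-\delta_0)/2}$, and take the notation of \S2.3. Apply Proposition \ref{prop-loc} to $\chi_Pf$ and $Z\cap P$, multiply by $|P|$, and sum over $P$. By Lemma \ref{lem-plank} and Theorem \ref{thm-up}, the terms $|P||\nu|$ have sum $O(\|f\|_2^2)$. Moreover,
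$$\sum_P(w_N*1_P)1_{\R^n\setminus3P}\lesssim(bN)^{-1}.$$
For every $\gamma>0$ and $\rho=1_Z$ we therefore have
\begin{equation}\label{step}
\int(w_N*\rho)|f|^2\le\Big(\gamma+\frac C{bN}\Big)\|f\|_2^2+C_\gamma\int\rho|f|^2.
\end{equation}
Integrating over level sets extends this to all $0\le\rho\le1$.

Now let $f$ be general and $r$ large. Fix an integer $J\ge1/\delta_0$, and put $r_j=r^{j/J}$. Split $f$ smoothly into pieces with spectra in balls of radius $b=1/r_{j-1}$ centered on $\Sp$. Apply \eqref{step} to each piece, with $N=r_j$ and $\rho=w_{r_{j-1}}*1_Z$. This is allowed, since $bN^2\le r^{1+1/J}\le R^{(1-\delta_0)/2}$. Both weights are $r_{j-1}$-tempered, so \eqref{orth} gives, for any $\gamma_j>0$,
$$\cA(r_j,f)\lesssim(\gamma_j+r^{-1/J})\|f\|_2^2+C_{\gamma_j}\cA(r_{j-1},f).$$
Lemma \ref{lem-rem} estimates $\cA(r_0,f)$. Choosing $\gamma_J,\gamma_{J-1},\dots$ in turn proves (i) for $r\ge r(n,\delta_0,\gamma)$. For smaller $r$, (i) is Lemma \ref{lem-rem}.

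(ii) Dilate space by $\lambda$, and put $R=\lambda^{1+\alpha+\delta}$ and $r=\lambda^{(1+\alpha)/2}$. Then $f$ has spectrum in $\Sp[1/R]$, and $r\le R^{1/2-\delta_0}$ with $\delta_0=\delta/(4+2\delta)$. The dilated set $Z$ has density at least $\gamma_0$ in every box with one side $L_0r^2$ and other sides $L_0r$.

Split $f$ smoothly into pieces $f_\tau$ at frequency scale $1/r$. Each has spectrum in a box with one side $C/r^2$ and other sides $C/r$. After a linear change of variables, \eqref{LS} gives $\|f_\tau\|_2^2\lesssim\cA(0,f_\tau)$. By \eqref{bern} and \eqref{orth},
$$\|f\|_2^2\lesssim\sum_\tau\cA(r,f_\tau)\lesssim\cA(r,f).$$
We conclude by (i), with $\gamma$ small.
\end{proof}

\section{Observability inequalities for fractional Schr\"odinger equations}

Theorem \ref{thm-uc} controls the high energies through the resolvent argument of \cite{BZ}. The parabolic inequality \eqref{WZ} controls the low energies.

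\begin{proof}[\textbf{Proof of Theorem \ref{thm-gcc}}]
After adding a constant to $a$, we may assume $H\ge0$. Choose $\delta>0$ with $\alpha+\delta<s-1$. For large $\lambda$, outside the annulus of Theorem \ref{thm-uc}(ii),
$$||\xi|^s-\lambda^s|\gtrsim\lambda^{s-1-\alpha-\delta}.$$
Split $v\in H^s(\R^n)$ accordingly, with $\tau=\lambda^s$, and absorb the bounded potential. We obtain, for large $|\tau|$,
\begin{equation}\label{res}
\|v\|_2^2\le C\|v\|_{L^2(E)}^2+\epsilon(\tau)\|(H-\tau)v\|_2^2,\qquad\lim_{|\tau|\to\infty}\epsilon(\tau)=0.
\end{equation}
For negative $\tau$ this is immediate from $H\ge0$.

Suppose that \eqref{obs} fails for some $T$. Then there are solutions $u_k$ with $\|u_k(0)\|_2=1$ and $\int_0^T\|u_k\|_{L^2(E)}^2\d t\to0$. Fix a nonzero $\chi\in C_c^\infty(0,T)$ and put
$$v_k(\tau)=\int\chi(t)e^{it\tau}u_k(t)\d t=\widehat\chi(H-\tau)u_k(0).$$
Plancherel's theorem gives $\int\|v_k\|_{L^2(E)}^2\d\tau\to0$ and
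$$\int\|v_k\|_2^2\d\tau=2\pi\|\chi\|_2^2,\qquad\int\|(H-\tau)v_k\|_2^2\d\tau=2\pi\|\chi'\|_2^2.$$
By \eqref{res}, there is $\tau_0$ such that
\begin{equation}\label{lowmass}
\liminf_{k\to\infty}\int_{|\tau|\le\tau_0}\|v_k(\tau)\|_2^2\d\tau>0.
\end{equation}

On the other hand, $F_k(z)=1_Ee^{-izH}u_k(0)$ is holomorphic in the lower half-plane and has norm at most one. By subharmonicity and Jensen's inequality,
$$\log\|F_k(-i)\|_2\le\int_0^T\log\|F_k(t)\|_2\,\frac{\d t}{\pi(1+t^2)}\longrightarrow-\infty.$$
Since $E$ is thick, \eqref{WZ} gives $\|e^{-H}u_k(0)\|_2\to0$. So the spectral measures of $u_k(0)$ tend to zero on bounded sets, and $v_k(\tau)\to0$ for every $\tau$. By dominated convergence, this contradicts \eqref{lowmass}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm-ob}}]
Theorem \ref{thm-gcc} with $\alpha=1$ shows that (i) implies (iii), and (iii) clearly implies (ii).

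Suppose that $E$ is not thick. Choose $x_k$ with $|E\cap B(x_k,k)|\to0$. Along a subsequence, $a(\cdot+x_k)$ converges locally uniformly to a bounded function. Let $u_k$ solve \eqref{Sch} with initial value $\phi(\cdot-x_k)$, where $\phi\in L^2(\R^n)$ is fixed and nonzero. By Duhamel's formula, $u_k(t,\cdot+x_k)$ converges in $C([0,T];L^2(\R^n))$. Multiplication by $1_{E-x_k}$ tends strongly to zero. Hence $\int_0^T\int_E|u_k|^2\to0$ for every $T$, and (ii) fails.
\end{proof}

\end{document}
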